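\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcounter{stepctr}[section]
\newcommand{\step}[1]{\par\bigskip\refstepcounter{stepctr}\noindent Step \thestepctr: #1.\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\lbox}{\underline\dim_{\mathrm{B}}}
\newcommand{\ubox}{\overline\dim_{\mathrm{B}}}
\newcommand{\dimh}{\dim_{\mathrm{H}}}

\begin{document}
\title[Sum-product for sets of small dimension]{The sum-product problem for fractal sets of small dimension}
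\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $A\subset\R$ has sufficiently small Hausdorff dimension $s>0$, then the upper box dimension of $AA$ or the lower box dimension of $A+A$ is at least $1.51s$. The same holds with $A-A$ in place of $A+A$. For such $s$ this improves the bounds $29s/23$ and $33s/26$ of Cushman and O'Regan. It also passes the exponent $3/2$, which is the most that an estimate for the sum of the two dimensions can give. An example shows that $1.51$ cannot be replaced by $1.63$.
\end{abstract}
\maketitle

\section{Introduction}

A Borel subring of $\R$ has Hausdorff dimension $0$ or $1$. This answer to a question of Erd\H{o}s and Volkmann \cite{EV} is due to Edgar--Miller \cite{EM} and Bourgain \cite{Bou}. Bourgain's proof goes through the discretised ring conjecture of Katz and Tao \cite{KT}, and shows that a set of intermediate dimension grows by a definite amount under addition or multiplication. We are interested in the size of this growth, as measured by
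\begin{equation}\label{eq.max}
\max\{\ubox(AA),\lbox(A+A)\},\qquad \dimh A=s.
\end{equation}

The Furstenberg set theorem of Ren and Wang \cite{RW}, used as in Elekes \cite{El}, bounds \eqref{eq.max} below by $5s/4$ for $s\le 2/3$. Demeter and O'Regan \cite{DO} went beyond $5/4$ for sums and ratios. Cushman and O'Regan \cite{CO} then proved that \eqref{eq.max} is at least $29s/23$ for $s\le1/2$, and obtained $33s/26$ for differences. More is known when $A$ is regular. Orponen and Shmerkin \cite{OS} reach the exponent $3/2$ for Ahlfors regular sets of dimension at most $1/2$, and \cite{CSWZ} develops their theory of spread-out sets further.

The exponent $3/2$ is a natural barrier. There are sets with $\dimh A=\ubox(AA)=s$, and for these the two dimensions in \eqref{eq.max} add up to at most $3s$. Hence no lower bound for their sum, which is what Elekes' argument provides, can give more than $3s/2$. We pass this barrier for all sets of small dimension.

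\begin{theorem}\label{thm.main}
There is an absolute constant $s_0>0$ with the following property. If $A\subset\R$ is bounded and $0<\dimh A=s\le s_0$, then
\begin{align*}
\max\{\ubox(AA),\lbox(A+A)\}&\ge 1.51s,\\
\max\{\ubox(AA),\lbox(A-A)\}&\ge 1.51s.
\end{align*}
\end{theorem}

For comparison, $29/23$ and $33/26$ are both below $1.27$. The question of whether the correct bound for small $s$ might be $2s$ is raised in \cite{CO}. It is considerably smaller.

\begin{theorem}\label{thm.example}
For each $0<s<1/3$ there is a compact $A\subset[1,2]$ with $\dimh A=s$ for which $\ubox(AA)$, $\lbox(A+A)$ and $\lbox(A-A)$ are all less than $1.63s$.
\end{theorem}

Thus the best exponent for small $s$ lies between $1.51$ and $1.63$. We have not been able to determine it. The constant $s_0$ comes from Freiman's theorem and is very small, and we do not claim an improvement on \cite{CO} in the rest of the range $s\le 1/2$.

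Theorem \ref{thm.main} has two geometric ingredients (see Section \ref{sec.prelim} for notation). The first is \cite[Theorem 4.1]{RW}.

\begin{theorem}[Ren--Wang]\label{thm.RW}
Given $0<u\le1$, $0<t\le2$ and $\e>0$, there is $\eta>0$ such that the following holds for small dyadic $\de$. Let $\cP$ be a $(\de,t,\de^{-\eta})$-set of dyadic $\de$-squares in $[0,1)^2$. For each $Q\in\cP$ let $\cT(Q)$ be a $(\de,u,\de^{-\eta})$-set of $\sim M$ dyadic $\de$-tubes meeting $Q$. Then
\[
\#\bigcup_{Q\in\cP}\cT(Q)\gtrsim_\e M\de^{-\min\{t,(t+u)/2,1\}+\e}.
\]
\end{theorem}

The second is a projection theorem, which we prove in Section \ref{sec.proj}. Call a probability measure $\mu$ on $[1,2]$ \emph{$s$-admissible} if for some $C$
\[
\mu(B(x,r))\le Cr^s,\qquad N_r(\operatorname{spt}\mu)\le Cr^{-2s}\qquad (x\in\R,\ 0<r\le1).
\]

\begin{theorem}\label{thm.proj}
Given $K\ge1$ and $0<\e<1$, the following holds for all sufficiently small $s>0$. Let $X$ have an $s$-admissible law $\mu$, and let $T$ be large in terms of $\mu,s,K,\e$. Let $(x,y)$ be a random vector, independent of $X$, with values in a set $E\subset[0,1)^2$ satisfying $N_{2^{-T}}(E)\le2^{KsT}$. Then
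\[
H\big([x]_{T/2}\mid X,[y+Xx]_T\big)\le\e sT.
\]
\end{theorem}

Here is an outline. For Theorem \ref{thm.proj} we show that if the fibres of the projection branch at scale $2^{-a}$ and the directions branch at scale $2^{-c}$, then typically the projection has almost full branching near scale $2^{-a-c}$. This step is in the spirit of Hochman's inverse theorem \cite{Ho} and of the product structure arguments in \cite{Or,OS}. Large fibres would therefore produce a set of \emph{scales} with a small sumset, which we exclude using Freiman's theorem.

Now suppose that $A+A$ and $AA$ have dimension close to $3s/2$. Then $A$ has additive and multiplicative fibres of dimension about $s/2$. By Theorem \ref{thm.proj} these are transverse, so together they account for nearly all of $A$. This is not yet a contradiction, and we have to use the fact that translations and dilations do not commute. For independent $X,Y,Y'\in A$, the identity
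\[
Y'+(X+Y)\cdot\frac{X}{X+Y}=X+Y'
\]
places the point $(X/(X+Y),Y')$ on a line determined by $X+Y$ and $X+Y'$. After a suitable conditioning, transversality shows that the mutual information of the point and the line has dimension only about $s/2$. Theorem \ref{thm.RW} forces it to be larger. Entropy was used earlier for the discretised sum-product problem by M\'ath\'e and O'Regan \cite{MO}.

\section{Preliminaries}\label{sec.prelim}

Logarithms are to base $2$, and $N_\de$ is the $\de$-covering number. A set $P$ is a \emph{$(\de,t,C)$-set} if $N_\de(P\cap B(x,r))\le Cr^tN_\de(P)$ for all $x$ and $r\ge\de$. A \emph{dyadic $\de$-tube} is the union of the lines $y=ax+b$ with $(a,b)$ in a dyadic $\de$-square of $[-1,1]\times\R$. We identify it with that square.

For a random vector $V$, let $[V]_T$ be the dyadic cube of side $2^{-\lfloor T\rfloor}$ containing $V$. We write $H$ for Shannon entropy and $I$ for mutual information. For discrete $V$, we write $\PP(V\mid W)$ for the conditional probability of the value that $V$ actually takes. If $V$ has at most $M$ values, then
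\begin{equation}\label{eq.tail}
\PP\big({-\log\PP(V\mid W)}>\log M+t\big)\le2^{-t}.
\end{equation}
If $W_1,W_2$ are conditionally independent given $(V,W_0)$, then
\begin{equation}\label{eq.sub}
H(V\mid W_0,W_1)+H(V\mid W_0,W_2)\le H(V\mid W_0)+H(V\mid W_0,W_1,W_2).
\end{equation}

The next statement combines the Balog--Szemer\'edi--Gowers theorem with Freiman's theorem; see \cite[Chapters 2 and 5]{TV}.

\begin{theorem}\label{thm.Freiman}
Let $U,V,W\subset\Z$ have at most $N$ elements each. Suppose that $u+v\in W$ for at least $N^2/C$ pairs $(u,v)\in U\times V$. Then there is a generalised arithmetic progression $Q$ of rank $O_C(1)$ with $\#Q\lesssim_C N$ and $\#(U\cap Q)\gtrsim_C N$.
\end{theorem}

We shall need to know that a sparse progression misses a long range of distances.

\begin{lemma}\label{lem.gap}
Let $Q\subset\Z$ be a generalised arithmetic progression of rank $d$, and let $\Lambda\ge2$ and $1\le L<n$ be integers. If $Q-Q$ meets $[\ell,\Lambda\ell]$ for every real $\ell\in[L,n/\Lambda]$, then $\#(Q-\{1,\dots,L\})\gtrsim_{d,\Lambda}n$.
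\end{lemma}

\begin{proof}
Write $Q-Q=\pi(B)$, where $B\subset\Z^d$ is a symmetric box and $\pi$ is linear. For an integer $\ell$, let $V_\ell$ be the real span of $\{z\in B:|\pi z|\le\ell\}$, and let $S_\ell=\pi(B)+\{-\ell,\dots,\ell\}$. Choose integers $L=\ell_0<\dots<\ell_r=n$, with $r\le d+1$, such that $V_\ell$ is constant for $\ell_i\le\ell<\ell_{i+1}$.

We claim that each integer $k$ with $|k|\le\ell_{i+1}$ is a sum of $2\Lambda+d$ elements of $S_{\ell_i}$. This is clear if $\ell_{i+1}\le2\Lambda\ell_i$. Otherwise there is $z\in B$ with $\ell_{i+1}/(2\Lambda)\le\pi z\le\ell_{i+1}/2$, and so $z\in V_{\ell_i}$. Write $(k/\pi z)z=\sum_{j\le d}t_je_j$ with $e_j\in B$ and $|\pi e_j|\le\ell_i$. The lattice point $z'=\sum_j\lfloor t_j\rfloor e_j$ is a sum of $2\Lambda+d$ elements of $B$, and $|\pi z'-k|\le d\ell_i$. This proves the claim.

By iteration, every integer in $[-n,n]$ is a sum of $O_{d,\Lambda}(1)$ elements of $S_L$. These sums are covered by $O_{d,\Lambda}(1)$ translates of $Q-\{1,\dots,L\}$.
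\end{proof}

Finally, we construct a random variable which absorbs the fibres of $X\pm Y$. The proof is a form of the fibring inequality used in \cite{GGMT}.

\begin{lemma}\label{lem.absorb}
Let $X,Y$ be bounded, independent and identically distributed real random variables, and fix a sign $\pm$. For $N\ge1$ let $u_N,u_N'$ each be a sum of $N$ copies of $X-Y$, all copies being independent of one another and of $X,Y$. Put $v_N=u_N+u_N'$. For every $T$ and every integer $k\ge1$ there is $N\le3^k$ with
\[
H\big([X+u_N]_T\mid[X\pm Y]_T,[v_N]_T\big)-H\big([u_N]_T\mid[v_N]_T\big)\le\tfrac2kH([X]_T)+O(1).
\]
\end{lemma}

\begin{proof}
We suppress the brackets and all $O(1)$ errors. Put $\phi_N=H(X+u_N)-H(u_N)\in[0,H(X)]$. As $u_N$ is symmetric, this is unchanged when $X$ is replaced by $-X$. Choose $N\in\{1,3,\dots,3^{k-1}\}$ with $\phi_N-\phi_{3N}\le H(X)/k$. We have
\begin{align*}
H(X+u_N)+H(\pm Y+u_N')&\ge H(X\pm Y+v_N)+H(X+u_N\mid X\pm Y,v_N),\\
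H(u_N)+H(u_N')&=H(v_N)+H(u_N\mid v_N).
\end{align*}
The Kaimanovich--Vershik inequality \cite{KV} states that $H(U+V+W)-H(V+W)\le H(U+V)-H(V)$ for independent $U,V,W$. Two applications give $H(X\pm Y+v_N)-H(v_N)\ge2\phi_{3N}$. Subtracting the displayed lines bounds the quantity in the lemma by $2\phi_N-2\phi_{3N}$.
\end{proof}

\section{The projection estimate}\label{sec.proj}

We prove Theorem \ref{thm.proj}, and then put it in the form needed later.

\step{Pre-processing}
Set $m=\lceil100/(\e s)\rceil$, $\rho=2^{-m}$ and $n=\lfloor T/(2m)\rfloor$. In Steps 1--4, $z_j$ denotes the dyadic interval of length $\rho^j$ containing $z\in\R$. Call $\theta\in[1,2]$ \emph{exceptional} if $H(x_n\mid(y+\theta x)_{2n})\ge\e smn$. We show that the exceptional set has $\mu$-measure at most $\e$. This bounds the entropy in the theorem by $(K+1)\e sT+O(m)$, which suffices after decreasing $\e$.

Let $\omega$ be uniform on $[0,1)$ and independent of $(x,y)$, and put $w^\theta=y+\theta x+\omega$. For integers $0\le a<n$ and $b>a$, set $J=\lceil(b-a)^{1/8}\rceil$ and
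\[
R^\theta_{a,b}=(\omega,x_a,w^\theta_{b-J}),\qquad
\Delta^\theta(a,b)=I\big(x_{a+2J};w^\theta_{b+2J}\mid R^\theta_{a,b}\big).
\]
By the chain rule, $\Delta^\theta(a,b)$ is the sum of $I(x_{i+1};w^\theta_{j+1}\mid\omega,x_i,w^\theta_j)$ over $a\le i<a+2J$ and $b-J\le j<b+2J$. The sum of these terms over all $i<3n$ and all $j$ is at most $H(x_{3n})\le3mn$. Hence, for $c_0\le n$,
\[
\sum_{a<n}\ \sum_{a<b\le a+c_0}\Delta^\theta(a,b)\lesssim c_0^{1/4}mn.
\]
Say that an integer $c\in[2,n]$ is \emph{good for $\theta$} if
\[
\sum_{a<n}\ \sum_{1\le r\le c^{1/8}}\Delta^\theta(a,a+c-r)\le c^{-1/4}n.
\]
For each $\theta$, all but $O(mc_0^{5/8})$ of the integers $2\le c\le c_0$ are good.

\step{Branching of the directions}
Let $\cF(\theta)$ be the set of $c$ which are good both for $\theta$ and for some $\theta'$ with $\rho^{c+1}\le|\theta-\theta'|\le\rho^c$.

\begin{lemma}\label{lem.levels}
There is $L_0$, depending only on $\mu,s,\e$, such that all $\theta$ outside a set of $\mu$-measure at most $\e$ satisfy
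\begin{equation}\label{eq.levels}
\#(\cF(\theta)\cap[L,4L))\ge sL\qquad\text{for all integers }L_0\le L\le n/4.
\end{equation}
\end{lemma}

\begin{proof}
We count the intervals $\theta_{4L}$ for those $\theta\in\operatorname{spt}\mu$ which fail at a given $L$. There are $O_\mu(\rho^{-2sL})$ choices of $\theta_L$. There are at most $2^{3L}$ choices for the set of $c\in[L,4L)$ which lie in $\cF(\theta)$ or are not good for $\theta$. This set has at most $sL+O(mL^{5/8})$ elements, and at each of them there are $\rho^{-1}$ choices of $\theta_{c+1}$ given $\theta_c$. At any other $c$, the points of $\theta_c$ for which $c$ is good include $\theta$ and all lie within $\rho^{c+1}$ of it. This leaves at most $3$ choices of $\theta_{c+1}$.

Each $\theta_{4L}$ has measure $O_\mu(\rho^{4sL})$, so the total measure is $\lesssim_\mu6^{3L}\rho^{sL-O(mL^{5/8})}$. Since $sm\ge100$, this is at most $2^{-L}$ for large $L$. Now sum over $L$.
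\end{proof}

Suppose, for a contradiction, that some exceptional $\theta$ satisfies \eqref{eq.levels}. We fix it and drop it from the notation.

\step{Branching of the fibres and of the projection}
We define two random sets of integers. Let $\Gamma$ consist of those $a<n$ for which the law of $x$ given $(\omega,x_a,w_{2n})$ gives mass at most $1-\rho$ to every interval of length $2\rho^{a+1}$.

Put $\iota_a=-\log\PP(x_{a+1}\mid\omega,x_a,w_{2n})$ and $\iota=\sum_{a<n}\iota_a$. When $a\notin\Gamma$, the conditional mean of $\iota_a$ is at most $1+\log3+\rho m\le3$. By \eqref{eq.tail}, the conditional mean of $(\iota_a-m)_+$ is always at most $2$. Thus $\E(\iota-m\#\Gamma)_+\le3n$. Also $\E(\iota-3Ksmn)_+\le2$ by \eqref{eq.tail}, and $\E\iota\ge\e smn-1$ because $\theta$ is exceptional. It follows that $\E\min\{\#\Gamma,3Ksn\}\ge\e sn/2$, and so
\begin{equation}\label{eq.Gamma}
\PP(\#\Gamma\ge\e sn/4)\ge\e/(12K).
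\end{equation}

Next let $E_b$ be the event that $\PP(w_{b+1}\mid\omega,w_b)\le\rho^{1/2}$. Then $\frac m2\sum_{b<2n}\PP(E_b)\le H(w_{2n}\mid\omega)\le3Ksmn$. Let $\cB$ consist of those $b<2n$ for which $\PP(E_b\mid R_{a,b})\ge1/2$ for some $a<\min\{b,n\}$. For fixed $b$, the $\sigma$-algebras generated by $R_{a,b}$ increase with $a$. Doob's maximal inequality therefore gives
\begin{equation}\label{eq.B}
\E\#\cB\le12Ksn.
\end{equation}

\begin{lemma}\label{lem.sumscales}
If $c\in\cF$ and $1\le r\le c^{1/8}$, then
\[
\E\#\big((\Gamma+c-r)\setminus\cB\big)\lesssim_{m,r}c^{-1/8}n.
\]
\end{lemma}

\begin{proof}
Take $\theta'$ from the definition of $\cF$. Fix $a<n$, and put $b=a+c-r$, $R=R_{a,b}$ and $\xi=x_{a+2J}$. Let $\bar x,\bar\xi$ be the left endpoints of $x_a,\xi$, and define
\[
w'=w+(\theta'-\theta)(x-\bar x),\qquad\tau=(\theta'-\theta)(\bar\xi-\bar x),\qquad R'=(\omega,x_a,w'_{b-J}).
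\]
Given $x_a$, the number $w'-y-\theta'x$ is a fixed translate of $\omega$, so it is uniform modulo $1$. Hence $I(\xi;w'_{b+2J}\mid R')=\Delta^{\theta'}(a,b)$. Moreover $|w'-w-\tau|\le\rho^{b+2J}$, and $\PP(R\ne R')\le\rho^J$ since $|w'-w|\le\rho^b$.

Let $\zeta$ be uniform on $[0,\rho^{b+J}]$ and independent of everything else. Let $\nu_R$ be the law of $w+\zeta$ given $R$, and $\nu'_{R'}$ the law of $w'+\zeta$ given $R'$, defined arbitrarily at values that do not occur. Put
\[
\kappa_a=\Delta^\theta(a,b)^{1/2}+\Delta^{\theta'}(a,b)^{1/2}+\rho^J.
\]
Moving $w$ or $w'$ by $O(\rho^{b+2J})$ before adding $\zeta$ costs $O(\rho^J)$ in total variation. By this and Pinsker's inequality, consecutive laws in the following list are within $O(\kappa_a)$ in total variation:
\begin{enumerate}
\item $(R,\xi)$ followed by a sample from the translate $\nu_R+\tau$;
\item $(R,\xi,w+\zeta+\tau)$;
\item $(R',\xi,w'+\zeta)$;
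\item $(R',\xi)$ followed by a sample from $\nu'_{R'}$;
\item $(R,\xi)$ followed by a sample from $\nu'_R$.
\end{enumerate}
So $D=\|(\nu_R+\tau)-\nu'_R\|_{\mathrm{TV}}$ has mean $O(\kappa_a)$. By Markov's inequality, outside an event of probability $O_{m,r}(\kappa_a)$ we have
\begin{equation}\label{eq.D}
\PP(D>\rho^{r+3}\mid\omega,x_a,w_{2n})<\rho.
\end{equation}
Since $c$ is good for $\theta$ and $\theta'$, Cauchy--Schwarz gives $\sum_a\kappa_a\lesssim c^{-1/8}n$. It remains to show that \eqref{eq.D} and $a\in\Gamma$ together imply $b\in\cB$.

Note that $(\omega,x_a,w_{2n})$ determines $R$. As $a\in\Gamma$, there are two values of $x$, more than $2\rho^{a+1}$ apart, at which $D\le\rho^{r+3}$. The difference of the two corresponding values of $\tau$ is a number $\tau_0$ with
\[
\rho^{b+r+2}\le|\tau_0|\le\rho^{b+1},\qquad\|(\nu_R+\tau_0)-\nu_R\|_{\mathrm{TV}}\le2\rho^{r+3}.
\]
Let $S$, which depends only on $\omega$, be the union of the intervals $w_{b+1}$ on which $E_b$ fails, and let $S^+=S+[0,\rho^{b+1}]$. Each dyadic interval of length $\rho^b$ contains at most $\rho^{-1/2}$ of these intervals. So any arithmetic progression with difference $\tau_0$ and $\lfloor\rho^b/|\tau_0|\rfloor\le\rho^{-r-2}$ terms has a proportion at most $20\rho^{1/2}$ of its terms in $S^+$. Averaging the translates of $\nu_R$ along such a progression gives $\nu_R(S^+)\le20\rho^{1/2}+2\rho<1/2$. Since $w\in S$ implies $w+\zeta\in S^+$, we obtain $\PP(E_b\mid R)\ge1/2$.
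\end{proof}

\step{Freiman's theorem for the scales}
In this step, implicit constants depend only on $K$ and $\e$. For each power $L$ of $8$ in $[L_1,n/4]$, pick $c_L\in\cF\cap[L,4L)$. By Lemma \ref{lem.sumscales}, we can fix $L_1\ge L_0$, independently of $n$, $\theta$ and $(x,y)$, so that
\[
D_1=\sum_L\#\big((\Gamma+c_L-1)\setminus\cB\big)
\]
has mean at most $s^2n$. Choose $\cF^*\subset\cF\cap[n/5,n]$ with $\lceil sn/5\rceil$ elements. For large $n$, the same bound holds for the mean of
\[
D_2=\frac1{\#\cF^*}\sum_{c\in\cF^*}\sum_{r=1}^{L_1}\#\big((\Gamma+c-r)\setminus\cB\big).
\]
By \eqref{eq.Gamma}, \eqref{eq.B} and Markov's inequality, there is an outcome with
\[
\#\Gamma\gtrsim sn,\qquad\#\cB\lesssim sn,\qquad D_1+D_2\lesssim s^2n.
\]

Write $U=\{1,\dots,L_1\}$. The bound on $D_2$ gives $\#(\Gamma-U)\lesssim sn$. For small $s$, it also shows that $a+c-1\in\cB$ for at least half of the pairs $(a,c)\in\Gamma\times\cF^*$. Theorem \ref{thm.Freiman} provides a progression $Q$ of rank $O(1)$ such that $Q$ and $\Gamma_1=\Gamma\cap Q$ both have $\sim sn$ elements. By Ruzsa's triangle inequality,
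\[
\#(Q-U)\le\frac{\#(Q-\Gamma_1)\,\#(\Gamma_1-U)}{\#\Gamma_1}\lesssim sn.
\]
Choose an integer $k=O(1)$ with $k\#\Gamma_1>\#\cB+D_1$, and put $\Lambda=8^{k+1}$. If $s$ is small enough, Lemma \ref{lem.gap} gives $\ell\in[L_1,n/\Lambda]$ such that $Q-Q$ misses $[\ell,\Lambda\ell]$. As $L$ runs over the $k$ powers of $8$ in $[\ell,8^k\ell)$, the distances between the numbers $c_L$ lie in $[\ell,\Lambda\ell]$. The $k$ sets $\Gamma_1+c_L-1$ are therefore disjoint, and so $k\#\Gamma_1\le\#\cB+D_1$. This contradiction proves Theorem \ref{thm.proj}.

\begin{corollary}\label{cor.transverse}
Given $K\ge1$ and $0<\e<1$, the following holds for all sufficiently small $s>0$. Let $X$ have an $s$-admissible law. Let $(u,\lambda,Y)$ be independent of $X$, with values in a compact subset of $\R\times(0,\infty)\times\R$ of upper box dimension less than $Ks$. Then for all large $T$,
\[
H\big([X+Y]_{(1-\e)T}\mid[X+u]_T,[\lambda(X+Y)]_T\big)\le\e sT.
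\]
\end{corollary}

\begin{proof}
Let $O$ denote the pair being conditioned on, and put $L=2\lfloor\e T/(8K)\rfloor$. At a cost of at most $\e sT/4$ we may also condition on $[u]_L$. Fix its value, with left endpoint $\bar u$. The vector $V=(V^1,V^2)=(\lambda,\lambda(Y-u+\bar u))$ is independent of $X$, and
\[
\lambda(X+Y)=V^2+(X+u-\bar u)V^1,\qquad|u-\bar u|\le2^{-L}.
\]
For an integer $0\le j\le T-L$, fix $[V]_j$ and let $W$ be the image of $V$ under the homothety taking this square to $[0,1)^2$. Then $O$ determines $[X]_L$ and $[W^2+XW^1]_L$ up to $O(1)$ possibilities. Apply Theorem \ref{thm.proj} to $W$, with $(8K^2/\e,\e/8,L)$ in place of $(K,\e,T)$. By independence, conditioning on $[X]_L$ instead of $X$ changes the entropy there by $O(1)$. Thus
\[
H\big([V]_{j+L/2}\mid[V]_j,O\big)\le\e sL/8+O(1).
\]
Summing over $j=0,L/2,L,\dots$ gives $H([V]_{T-L}\mid O)\le\e sT/4+O(1)$. Finally, $[\lambda]_{T-L}$ and $O$ determine $[X+Y]_{T-L}$ up to $O(1)$ possibilities.
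\end{proof}

\section{The sum-product and difference-product cases}

We prove both parts of Theorem \ref{thm.main} together. Fix a sign $\pm$ and put $\sigma=1.51$. We take $\gamma>0$ to be a small absolute constant, then $\eta>0$ small in terms of $\gamma$, and then $s_0$ small in terms of $\eta$. We assume that $1/\gamma$ and $1/\eta$ are integers.

\step{Pre-processing}
Suppose that the theorem fails. Decrease $s$ slightly, pass to a subset of $A$, dilate it and take its closure. We may then assume that $A\subset[1,2]$ is compact, that $\dimh A>s$, and that $\ubox(AA)$ and $\lbox(A\pm A)$ are less than $\sigma s$. In particular $\ubox A<2s$, so Frostman's lemma gives an $s$-admissible measure $\mu$ on $A$. Let $X,Y,Y',Z$ be independent with law $\mu$, and set
\[
\theta=X\pm Y,\qquad z=X\pm Y',\qquad x=X/\theta,\qquad y=\pm Y'.
\]
Then $y+\theta x=z$. We regard $(x,y)$ as a point and $(\theta,z)$ as a line through it.

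There are arbitrarily large $T$ for which
\begin{equation}\label{eq.T}
\begin{gathered}
N_{2^{-T}}(A\pm A)\le2^{(\sigma+\gamma)sT},\\
H\big([V]_T\mid[V]_{(1-\eta^2)T}\big)\lesssim\eta sT\quad\text{for }V=X,\theta.
\end{gathered}
\end{equation}
Indeed, take $T^*$ with $N_{2^{-T^*}}(A\pm A)\le2^{\sigma sT^*}$, and pigeonhole among the numbers $(1-\eta^2)^jT^*$ with $0\le j<1/\eta$.

Apply Lemma \ref{lem.absorb} with $k=1/\eta$ to $X,Y$ and our sign, and call the resulting pair $(u,v)=(u_N,v_N)$. Apply it also to $\log X,\log Y$ and the sign $+$, and call the resulting pair $(\log\lambda,v')$. We take these two pairs independent of each other and of $X,Y,Y',Z$. Along a subsequence they do not depend on $T$. Their supports have upper box dimension $O_\eta(s)$.

\step{Passing to a uniform configuration}
From now on $V_t$ means $[V]_{tT}$, and a variable inside an entropy with no subscript has $t=1$. Consider the variables $V_t$, where $t\in[0,1]$ is rational and $V$ is either one of the finitely many real variables appearing in Steps 1--3, or $y+\bar\theta_cx$. Here $c\in[0,1]$ is rational and $\bar\theta_c$ is the left endpoint of $\theta_c$. For a finite tuple $W$ of these, put
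\[
h_T(W)=-\frac1{sT}\log\PP(W\mid v_1,v_1').
\]
By \eqref{eq.tail} these random variables are tight. So along a further subsequence, $\theta$ and all the $h_T(W)$ converge jointly in law. Call $h$ a \emph{profile} if $(\theta^*,h)$ is in the support of the limit law for some $\theta^*\ne0$. Since $\mu$ has no atoms, almost every $h$ is a profile. When $W$ involves only bounded variables, \eqref{eq.tail} also gives $\E h(W)=\lim H(W\mid v,v')/(sT)$.

Given a profile, a diagonal argument produces events $\Omega_T$ of probability at least $1/T$ on which $|\theta|\ge|\theta^*|/2$ and each $h_T(W)$ tends to $h(W)$ uniformly. Let $\PP_T=\PP(\,\cdot\mid\Omega_T)$. For any discrete $V$, the ratio $\PP_T(V)/\PP(V)$ lies in $[1/T,T]$ with $\PP_T$-probability at least $1-1/T$. Hence
\begin{equation}\label{eq.flat}
\PP_T(W\mid v_1,v_1')=2^{-(h(W)+o(1))sT}\quad\text{with $\PP_T$-probability }1-o(1).
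\end{equation}
In particular $h$ is a limit of normalised entropies under $\PP_T$, so it obeys the Shannon inequalities. We use conditional notation for $h$ in the usual way. By \eqref{eq.tail}, \eqref{eq.flat} is unaffected if $W$ is replaced by a tuple which determines it, and is determined by it, up to $O(1)$ possibilities on $\Omega_T$. In the same way $h$ and \eqref{eq.flat} extend by continuity to real $t$, and to real $c$ in the tuples $R_t$ of Step 4.

Every profile is additive over functions of disjoint subfamilies of $X,Y,Y',Z,u,\lambda$, because $h_T$ is. The Frostman condition and \eqref{eq.tail} give
\begin{equation}\label{eq.basic}
h(X_t)\ge t,\qquad h((XZ)_t),\,h((YZ)_t)\le\sigma t,\qquad h(\theta),\,h(z)\le\sigma+\gamma.
\end{equation}
The following quantities are non-negative and have mean $O(\eta)$:
\begin{gather}
h(V+u\mid W)-h(u)\quad\text{for }(V,W)=(X,\theta),\ (X,z),\ (Y',z);\label{eq.a}\\
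h(\lambda V\mid W)-h(\lambda)\quad\text{for }(V,W)=(X,XZ),\ (Z,XZ),\ (Z,YZ);\label{eq.b}\\
h(X\mid X+u,\lambda X),\qquad h(\theta\mid X+u,\lambda\theta);\label{eq.c}\\
h\big(X_{(1-\eta^2)t}\mid z_t,(XZ)_t\big)\quad\text{for }t=\gamma,2\gamma,\dots,1.\label{eq.d}
\end{gather}
For \eqref{eq.a} and \eqref{eq.b} this is Lemma \ref{lem.absorb}. For \eqref{eq.c} use \eqref{eq.T} and Corollary \ref{cor.transverse}, with $\e=\eta^2$ and the triples $(u,\lambda,0)$ and $(u,\lambda,\pm Y)$. For \eqref{eq.d} use the triple $(\pm Y',Z,0)$.

Consider also the four vectors
\[
\big(h(V),\,h(V\mid V+u),\,h(V\mid\lambda V)\big)\in[0,2]^3,\qquad V=X,Y,Y',Z.
\]
Their analogues for $h_T$ are independent and identically distributed given $(u,v,\lambda,v')$. By H\"older's inequality they agree to within $\gamma$ with probability $\gtrsim\gamma^9$. As $\eta$ is small, Markov's inequality lets us fix a profile for which this happens and for which every quantity in \eqref{eq.a}--\eqref{eq.d} is at most $\gamma$. Let $(f,\alpha,\beta)$ be the vector belonging to $X$.

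\step{Upper bound for the mutual information}
Put $\cC=(\lambda\theta,Y'+u)$, and define
\[
p(t)=h(x_t\mid\theta,z,\cC),\qquad q(t)=h(\theta_t\mid x,y,\cC),\qquad\cI=h(x,y\mid\cC)-p(1).
\]
Given $\cC$, the function $p$ describes the points on a line, $q$ describes the lines through a point, and $\cI$ is the mutual information of the point and the line. Both $p$ and $q$ are continuous and non-decreasing, and vanish at $0$.

\begin{lemma}\label{lem.upper}
Up to errors $O(\gamma)$, we have $\cI\le0.53$, and for $0\le t\le1$
\[
p(t)+q(t)\ge t-0.04,\qquad t-0.53\le p(t)\le0.51t.
\]
\end{lemma}

\begin{proof}
We omit all $O(\gamma)$ errors. Let $W,W'$ be tuples of functions of $X,Y,Y',Z$, with $W$ containing $\theta$. Then
\[
h(W'\mid W)-h(W'\mid W,X+u)\le h(X+u\mid\theta)-h(u)=0.
\]
So once we condition on $\theta$, we may condition on $X+u$ for free. The other five quantities in \eqref{eq.a} and \eqref{eq.b} are used in the same way. Since $X=\theta x$, this and independence give
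\begin{equation}\label{eq.pq}
p(t)=h(X_t\mid\theta,z),\qquad q(t)=h(X_t\mid x,\lambda X).
\end{equation}

Put $m=2f-\sigma$. By \eqref{eq.basic}, each of $h(X\mid\theta)$, $h(X\mid z)$, $h(Z\mid XZ)$ and $h(Z\mid YZ)$ is at least $m$. In particular $\beta\ge h(Z\mid XZ,\lambda Z)\ge m$. Apply \eqref{eq.sub} to $V=X$ with $(W_0,W_1,W_2)=(X+u,\theta,z)$, and to $V=Z$ with $(\lambda Z,XZ,YZ)$. As $(XZ,YZ)$ determines $x$, we get
\begin{align}
p(1)&\ge h(X\mid\theta)+m-\alpha\ge2m-\alpha,\label{eq.P}\\
q(1)&\ge h(X\mid XZ,YZ,\lambda X)=h(Z\mid XZ,YZ)\ge2m-\beta.\label{eq.Q}
\end{align}
A third application, to $V=X$ with $(X_t,X+u,\lambda X)$, together with \eqref{eq.c} gives
\[
h(X\mid X_t,X+u)+h(X\mid X_t,\lambda X)\le f-t.
\]
By \eqref{eq.pq}, the two terms on the left are at least $p(1)-p(t)$ and $q(1)-q(t)$. At $t=0$ they are $\alpha$ and $\beta$. Hence
\begin{equation}\label{eq.tails}
\alpha+\beta\le f,\qquad p(1)-p(t)+q(1)-q(t)\le f-t.
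\end{equation}
Combining \eqref{eq.P}--\eqref{eq.tails} with $\alpha\le f-m$ and $f\ge1$, we obtain
\begin{align*}
p(t)+q(t)&\ge t+4m-2f\ge t+6-4\sigma=t-0.04,\\
p(t)&\ge t+3m-2f\ge t+4-3\sigma=t-0.53.
\end{align*}
For $t$ as in \eqref{eq.d}, $p((1-\eta^2)t)$ is at most
\[
h(X_{(1-\eta^2)t}\mid z_t)\le h((XZ)_t)-h((XZ)_t\mid X,Y')\le(\sigma-1)t,
\]
where we used $h(Z_t)\ge t$. Monotonicity gives $p(t)\le0.51t$ for all $t$.

Finally, the second quantity in \eqref{eq.c} shows that
\[
h(\theta\mid\lambda\theta)\le h(X+u)-h(X+u\mid X,Y,\lambda)=h(X+u)-h(u)=f-\alpha.
\]
Expanding $h(x,\theta\mid\lambda\theta)$ in two ways gives $h(x\mid\lambda\theta)+q(1)=h(\theta\mid\lambda\theta)+h(X\mid\theta)$. Also $h(y\mid Y'+u)=\alpha$. Therefore
\[
\cI\le f+h(X\mid\theta)-p(1)-q(1)\le f+\alpha+\beta-3m\le3\sigma-4f\le0.53.\qedhere
\]
\end{proof}

\step{Lower bound for the mutual information}
Put $\nu=0.3$, and let $c$ minimise $q(t)-\nu t$ on $[0,1]$. Then $q(c)\le\nu c$, so Lemma \ref{lem.upper} gives
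\begin{equation}\label{eq.cbound}
p(c)\ge0.7c-0.04-O(\gamma),\qquad c\le4/19+O(\gamma).
\end{equation}

\begin{lemma}\label{lem.lower}
There is $a\in[0,1-c]$ with $p(a)=0$ and
\[
(1+s)\cI\ge p(c)+p(1-c)+\nu(1-c-a).
\]
\end{lemma}

\begin{proof}
For $0\le t\le1-c$ define
\[
R_t=\big(\theta_c,x_t,(y+\bar\theta_cx)_{t+c}\big),\qquad k(t)=h(R_t\mid\theta_c,\cC),\qquad G(t)=k(t)-p(t).
\]
Thus $R_t$ records a parallelogram containing the point and aligned with the line. We have $y+\bar\theta_cx=z-(\theta-\bar\theta_c)x$, so $h(R_t\mid\theta,z,\cC)=p(t)$. Hence $G(t)$ is the mutual information of $R_t$ and the line, given $(\theta_c,\cC)$. In particular $G$ is non-decreasing and $0\le G\le\cI$. Moreover
\begin{equation}\label{eq.G0}
G(0)=h(z_c\mid\theta_c,\cC)\ge h(Y'_c\mid X,Y,\lambda,Y'+u)=h(Y'_c\mid Y'+u)\ge p(c).
\end{equation}

Let $\Phi(\tau)=\min\{\tau,(\tau+\nu)/2,1/s\}$. We claim that if $\tau>0$ and $k(t)\ge k(t_1)+\tau(t-t_1)$ on $[t_1,t_2]$, then
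\begin{equation}\label{eq.claim}
G(t_2)-G(t_1)\ge\Phi(\tau)(t_2-t_1).
\end{equation}
To see this, work under $\PP_T$. Put $l=t_2-t_1$, $\de=2^{-\lfloor lT\rfloor}$ and $S=(v_1,v_1',\cC_1,R_{t_1})$. Rescale the coordinates $x$ and $y+\bar\theta_cx$ so that the parallelogram $R_{t_1}$ becomes $[0,1)^2$. The line then has slope $-2^{\lfloor cT\rfloor}(\theta-\bar\theta_c)\in[-1,0]$. Let $Q$ be the dyadic $\de$-square containing the rescaled point, and $\mathbf T$ the dyadic $\de$-tube of the rescaled line. Given $S$, and up to $O(1)$ possibilities, $Q$ is equivalent to $R_{t_2}$, the pair $(Q,\mathbf T)$ is equivalent to $(R_{t_2},\theta_{c+l})$, and $\mathbf T$ is determined by $(\theta_1,z_1)$.

Let $M=2^{h(\theta_{c+l}\mid R_{t_2},\cC)sT}$. By the choice of $c$,
\[
h(\theta_{c+r}\mid R_{t_2},\cC)\ge q(c+r)-q(c)\ge\nu r\qquad(0\le r\le l).
\]
So \eqref{eq.flat} gives the following outside an event of probability $o(1)$, simultaneously for all dyadic $\Delta\in[\de,1]$.
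\begin{itemize}
\item Given $S$, the square $Q$ has probability $2^{-(k(t_2)-k(t_1)+o(1))sT}$, and the $\Delta$-square containing it has probability at most $\de^{-o(1)}\Delta^{s\tau}$.
\item Given $(S,Q)$, the tube $\mathbf T$ has probability $M^{-1}\de^{o(1)}$, and the $\Delta$-tube containing it has probability at most $\de^{-o(1)}\Delta^{s\nu}$.
\end{itemize}
Fix $\e>0$. Let $E$ be the event that these statements hold and that $\PP_T(\mathbf T\mid S)\ge M^{-1}\de^{s\Phi(\tau)-\e}$. Suppose that $\PP_T(E)\ge\e$ for arbitrarily large $T$. Fix a value of $S$ given which $E$ has probability at least $\e$. Let $\cP$ be the set of squares $Q$ given which $E$ has probability at least $\e/2$, and let $\cT(Q)$ be the set of tubes occurring with $Q$ on $E$. The squares in $\cP$ have total probability at least $\e/2$. Therefore $\cP$ is a $(\de,s\tau,\de^{-o(1)})$-set, and each $\cT(Q)$ is a $(\de,s\nu,\de^{-o(1)})$-set of $M\de^{o(1)}$ tubes. After pigeonholing their cardinalities, Theorem \ref{thm.RW} yields at least $M\de^{-s\Phi(\tau)+\e/2}$ tubes. By the definition of $E$ their probabilities add up to more than $1$, which is absurd.

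It follows that $H(\mathbf T\mid S)\ge\log M+(\Phi(\tau)l-o(1))sT$, whereas $H(\mathbf T\mid S,Q)=\log M+o(T)$. Since $I(Q;\theta_1,z_1\mid S)\ge I(Q;\mathbf T\mid S)-O(1)$, this proves \eqref{eq.claim}.

We now use a standard multiscale decomposition. Let $\underline k$ be the greatest convex minorant of $k$, and let $t_1<t_2$ be points where $\underline k=k$. Subdivide $[t_1,t_2]$ at the points where the slope of $\underline k$ crosses a multiple of $\e$. At these points also $\underline k=k$, so \eqref{eq.claim} applies to each piece. Letting $\e\to0$ gives $G(t_2)-G(t_1)\ge\int_{t_1}^{t_2}\Phi(\underline k')$.

Let $a\le b$ minimise $k(t)-\nu t$ and $k(t)-(2/s-\nu)t$ respectively. On $[0,a]$ we get $G(a)-G(0)\ge k(a)-k(0)$, which means that $p(a)=0$. On $[a,b]$ we get $2(G(b)-G(a))\ge k(b)-k(a)+\nu(b-a)$, that is,
\[
G(b)-G(a)\ge p(b)+\nu(b-a).
\]
On $[b,1-c]$ we get
\[
\cI\ge G(1-c)-G(b)\ge(1-c-b)/s\ge p(1-c)-p(b),
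\]
since $p$ is $(1/s)$-Lipschitz. In particular $1-c-b\le s\cI$. Adding these increments to \eqref{eq.G0} proves the lemma.
\end{proof}

We can now finish the proof of Theorem \ref{thm.main}, omitting errors $O(\gamma+s)$. By Lemma \ref{lem.upper} we have $a\le0.53$ and $p(1-c)\ge0.47-c$. So Lemma \ref{lem.lower} gives
\[
\cI\ge p(c)+0.77-1.3c-0.3a.
\]
If $c\le a$, then $p(c)=0$, and \eqref{eq.cbound} gives $c\le2/35$. Thus $\cI\ge0.536$. If $a<c$, then \eqref{eq.cbound} gives $\cI\ge0.73-0.9c\ge0.54$. In both cases we contradict the bound $\cI\le0.53$ of Lemma \ref{lem.upper}.

\section{An example}

We prove Theorem \ref{thm.example}. As in the discrete constructions of \cite{BW,BSSZ}, we multiply an additively structured set by a multiplicatively structured one. Here both consist of polynomials in a small number $\varepsilon$, and the size of the coefficients grows with the degree.

\step{The construction}
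Let $\kappa=15/7$ and $t_*=11/30$. For $0\le t\le1$ define
\[
w(t)=\kappa(t-t_*)_+,\quad p=\min\{w,1\},\quad g(t)=\min\{\kappa t,1-p(t)\},\quad f=1-p-g.
\]
The graph of $g$ is a tent over $[0,5/6]$, and
\begin{equation}\label{eq.integrals}
\int_0^1g=\frac{125}{336}>0.37,\qquad\int_0^1(2p-w)=\frac{311}{840}>0.37.
\end{equation}

Write $\langle d;N\rangle=\{(1+d)^l:l\in\Z,\ 0\le l<N\}$. Start with $A_1=\{1\}$ and a large number $T_1$. Given a finite set $A_{k-1}\subset\mathbb Q$ and $T_{k-1}$, choose an integer $L$ which is very large in terms of these and $k$. Put $\varepsilon=2^{-3L}$, $T_k=3Lk^2$ and $t_i=i/k^2$. With $i$ running over $k\le i<k^2$, define
\begin{gather*}
G=\prod_i\langle\varepsilon^i;\varepsilon^{-sg(t_i)}\rangle,\qquad
P=\sum_i\big\{l\varepsilon^{i+1/3}:l\in\Z,\ 0\le l<\varepsilon^{-sp(t_i)}\big\},\\
F=\prod_r\langle2^{-r^2};2^{2sr}\rangle\cdot\prod_i\langle\varepsilon^{i+2/3};\varepsilon^{-sf(t_i)}\rangle.
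\end{gather*}
Here $r$ runs over the positive integers with $T_{k-1}\le(r-1)^2$ and $r^2\le3L(k-1)$. Set $B_k=(F+P)G$ and $A_k=A_{k-1}B_k$. Let $A\subset[1,2]$ be the compact set of all products $\prod_{k\ge2}b_k$ with $b_k\in B_k$.

A point of $A$ is specified by one index $l$ for each progression above. Changing that index by one moves the point by an amount comparable to the \emph{step} of the progression, which is $d$ or $\varepsilon^{i+1/3}$. List the progressions by decreasing step. As $s<1/3$, the diameter of each is much smaller than the previous step. So two points whose indices first differ in a given progression are separated by a constant multiple of its step. The logarithms of consecutive steps have ratio tending to $1$. Since $f+g+p=1$, the progressions with step at least $2^{-\tau}$ allow $2^{(s+o(1))\tau}$ choices of indices. The mass distribution principle now gives $\dimh A=s$.

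\step{Sums and differences}
As $g(t)\le\kappa t$, each factor $(1+\varepsilon^i)^l$ of an element of $G$ is a polynomial in $\varepsilon$ whose $j$-th coefficient is at most $\varepsilon^{-s\kappa t_j}$. Hence each element of $PG$ has the form $\varepsilon^{1/3}\sum_jn_j\varepsilon^j$, where the $n_j$ are integers, $n_j=0$ for $t_j\le t_*$, and
\[
0\le n_j\le(j+1)^{k^2}\varepsilon^{-s\kappa(t_j-t_*)}.
\]
The terms with $j\ge k^2$ contribute $O_k(\de)$, where $\de=\varepsilon^{k^2-1}$. Clearing denominators, we find for $a,a'\in A_{k-1}$ that
\[
N_\de(aPG\pm a'PG)\le C_k\prod_{j<k^2}\varepsilon^{-sw(t_j)},
\]
where $C_k$ does not depend on $L$. Now $A$ lies within $O(\de)$ of $A_k$, and $B_k\subset FG+PG$. Therefore
\begin{align*}
\log N_\de(A\pm A)&\le2\log(\#A_{k-1}\,\#F\,\#G)+sT_k\Big(\int_0^1w+o(1)\Big)\\
&=sT_k\Big(2-\int_0^1(2p-w)+o(1)\Big).
\end{align*}
By \eqref{eq.integrals}, $\lbox(A\pm A)<1.63s$.

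\step{Products}
Put $\beta=2-\int_0^1g<1.63$. Since $\#(GG)\le2^{k^2}\#G$, we have $\#(A_kA_k)\le2^{(\beta+o(1))sT_k}$. Let $T_{k-1}\le\tau\le T_k$ and $t=\tau/T_k$. Then
\[
N_{2^{-\tau}}(AA)\lesssim\#(A_{k-1}A_{k-1})\,N_{2^{-\tau}}(B_kB_k).
\]
If $t\le t_*/2$, then $P\subset[0,2^{-\tau}]$, and only geometric progressions are visible at this scale. The last factor is then at most $2^{s(\tau-T_{k-1})+o(\tau)}$, so the right side is at most $2^{(\beta+o(1))s\tau}$.

If $t>t_*/2$, then $T_{k-1}=o(\tau)$. An element of $B_kB_k$ can be written as
\[
(xx'+yx'+y'x+yy')z,\qquad x,x'\in F,\quad y,y'\in P,\quad z\in GG.
\]
Here $y,y'\le2^{-(t_*-o(1))T_k}$. To locate this element to accuracy $O(2^{-\tau})$, it is enough to know $xx',y,y',z$ to accuracy $2^{-\tau}$, and $x$ to accuracy $2^{-(t-t_*+o(1))T_k}$. Thus
\[
\log N_{2^{-\tau}}(AA)\le sT_k\Big(t+\int_{t_*}^{\max\{t,t_*\}}\big(p(r)+f(r-t_*)\big)\,dr+o(1)\Big).
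\]
At $t=1$ the integral is at most $\int_0^1(p+f)=\beta-1$. The integrand equals $1$ for $r\le2t_*$, and is at least $\kappa t_*=11/14>\beta-1$ for $r\ge2t_*$. So the integral is at most $(\beta-1)t$ for every $t$. Hence $\ubox(AA)\le\beta s<1.63s$, which proves Theorem \ref{thm.example}.

\end{document}
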